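# Face numbers of the convex hull of a random walk: fluctuations and a STIT limit

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $S_0=0,S_1,\dots,S_n$ be a random walk in $\mathbb R^d$, $d\ge2$. Let $P_n$ be its convex hull, $f_m$ the number of $m$-dimensional faces of $P_n$, and $H_n=\sum_{\ell\le n}1/\ell$.

**Known results.** For the concave majorant of a one-dimensional walk, Sparre Andersen [SA] found the law of the number of faces. Abramson and Pitman [AP] described the whole majorant by a Poisson process.

For $P_n$, the known results on face numbers concern expectations. Baxter [B] proved $\mathbb Ef_0=2H_n$ in the plane, and facets were treated in [BB, VZ]. Kabluchko, Vysotsky and Zaporozhets [KVZ] computed every $\mathbb Ef_m$. In particular, with $\kappa_m=m!\left\{{d\atop m+1}\right\}$ (a Stirling number of the second kind),
$$\mathbb Ef_m\sim \frac{2\kappa_m}{(d-1)!}(\log n)^{d-1}.$$
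Limit laws are known for quantities such as perimeter and volume [WX, CSS], which are continuous functionals of the path. Face numbers are not. To my knowledge, no variance asymptotics, law of large numbers or limit law was known for them, even for the planar Gaussian walk.

**New results.** Throughout, the steps are i.i.d. with mean zero and have a density $p$ with $\sup_x(1+|x|)^Ap(x)<\infty$ for every $A$. After a linear map, their covariance is the identity. Let $\gamma(G)$ be the external angle of $P_n$ at a face $G$, and put
$$\Gamma_k=\sum_{\dim G=k}\gamma(G),\qquad W_n=\Gamma_1-H_n,\qquad V_n=\begin{cases}\frac12\log n,&d=2,\\ \log\log n,&d=3,\\ 1,&d\ge4.\end{cases}$$

**Theorem 1.** For $0\le m\le d-1$,
$$f_m-\mathbb Ef_m=\frac{2\kappa_m}{(d-2)!}(\log n)^{d-2}\Big(W_n+o\big(\sqrt{V_n}\big)\Big)\quad\text{in }L^2. \tag{1}$$

* If $d=2$ or $3$, then $W_n/\sqrt{V_n}$ converges to a standard normal variable, in law and with second moments.
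* If $d\ge4$, then $W_n$ converges, in law and with second moments, to a variable $Z_d$ whose law depends only on $d$. For large $\lambda$ we have $\mathbb Ee^{-\lambda Z_d}=\infty$, so $Z_d$ is neither constant nor Gaussian.

Hence $f_m/\mathbb Ef_m\to1$ in $L^2$ in every dimension, and one random variable drives the fluctuations of the whole $f$-vector. For the number of vertices,
$$\operatorname{Var}f_0\sim\begin{cases}2\log n,&d=2,\\ 4(\log n)^2\log\log n,&d=3,\\ c_d(\log n)^{2d-4},&d\ge4.\end{cases}$$

The second theorem identifies what replaces the Poisson process of [AP]. Let $\Theta$ be the motion-invariant measure on affine hyperplanes of $\mathbb R^{d-1}$ that gives mass $|x-y|/\pi$ to those separating $x$ from $y$. The *STIT tessellation* of Nagel and Weiss [NW] is built in a convex window during one unit of time. Each current cell is independently cut by hyperplanes arriving with intensity $\Theta$, and a cut extends only across that cell.

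**Theorem 2.** The normal fan of $P_n$, magnified by $\log n$, converges to the STIT tessellation in the following sense. Fix a unit vector $u$ and distinct $x_1,\dots,x_p\in u^\perp$. Group the $x_i$ according to the vertex of $P_n$ that is extreme in direction $u+x_i/\log n$. This partition converges in law to the partition of $x_1,\dots,x_p$ by STIT cells.

Schreiber and Thäle [ST] found a similar Gaussian/non-Gaussian transition for STIT tessellations by martingale methods, and Section 6 imitates their martingales. Our main tool is Baxter's cyclic-shift argument, used as a size-bias coupling. Biasing the walk by an edge amounts to inserting a loop at an extreme point. We show that this insertion changes the normal fan appreciably only locally.

## 2. Notation and basic tools

The weighted local limit theorem [BR, Theorem 19.2] shows that the density $p_\ell$ of $S_\ell/\sqrt\ell$ and the standard normal density $\varphi$ satisfy
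$$\sup_x(1+|x|)^A|p_\ell(x)-\varphi(x)|\le C_A\ell^{-1/2}.$$
So $p_\ell$ and its marginals are uniformly bounded, and the direction of $S_\ell$ has density $1+O(\ell^{-1/2})$ relative to the uniform law. By Doob's inequality, $\max_{j\le\ell}|S_j|/\sqrt\ell$ has uniformly bounded moments.

Put $t=\log n$ and $T=t+1$. The *depth* of an integer $g\ge1$ is $\sigma(g)=\log(n/g)$. The depth of a pair of times $i<j$ is $\sigma(j-i)$. A unit vector $v$ *exposes* the times that maximize $\langle v,S_j\rangle$, and we write $\tau(v)$ for the maximizer when it is unique. A *vertex time* is a time exposed by some $v$.

Let $E$ be a subspace of dimension $k+1\ge1$. Almost surely no $v\in E$ exposes more than $k+1$ times. An *$E$-facet* is a pair $(G,u)$, where the unit *normal* $u\in E$ exposes exactly $G=\{i_0<\dots<i_k\}$. It corresponds to a facet of the projection of $P_n$ on $E$. Its *gaps* are $g_a=i_a-i_{a-1}$, and its *edge vectors* are $\Delta_a=S_{i_a}-S_{i_{a-1}}$. Its depth is $\max_a\sigma(g_a)$, or $0$ if $k=0$. By the spherical Crofton formula, with $dE$ the invariant probability measure,
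$$\Gamma_k=\tfrac12\int\#\{E\text{-facets}\}\,dE. \tag{2}$$

Fix a small $\varepsilon>0$. For a parameter $s$ larger than a large constant $s_0$, put
$$h=s^\varepsilon,\qquad \eta=e^{-h},\qquad r=h^2/s,\qquad \rho=ne^{-2s}.$$
*Negligible* means $O(s^{-A})$ for every $A$, uniformly in $n$ and in fixed subspaces and directions. Constants $C$ in exponents do not depend on $\varepsilon$. A *cap* is a spherical cap of radius $10r$.

**Lemma 1 (insertion).** Let $1\le a\le k$, and let $Y$ be an independent walk of length $\ell\le n$. Given an $(E\cap Y_\ell^\perp)$-facet $(G,u)$ of $S[0,n-\ell]$, shift the increments of $Y$ cyclically to start at its $u$-maximum. Insert this *loop* at time $i_{a-1}$. The result is a path $\tilde S$ of length $n$ with an $E$-facet $(\tilde G,u)$. For $\Phi\ge0$,
$$\mathbb E\sum_{E\text{-facets with }g_a=\ell}\Phi(S,G,u)=\frac1\ell\,\mathbb E\sum_{(G,u)}\Phi(\tilde S,\tilde G,u).$$

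*Proof* (compare [B, BB, VZ]). Since $\langle u,Y_\ell\rangle=0$, insertion preserves the $u$-heights of the old points. Almost surely exactly one of the $\ell$ cyclic shifts stays below its starting height. Excising the $a$-th gap inverts the construction up to this choice of shift. Finally, the increments are exchangeable. ∎

Iterating gives the following.

**(P)** The mean number of $E$-facets with gaps $g_1,\dots,g_k$, where $\sum g_a\le n$, is $2/(g_1\cdots g_k)$. Under the normalized mean measure, the path consists of cyclic shifts of independent walks of lengths $g_a$, inserted at the $u$-maximum of an independent base walk. Here $u\in E$ is orthogonal to the $k$ total increments.

**Lemma 2.** Let $u,v$ be unit vectors and $\xi_j=\langle u,S_j\rangle$.

(a) If $x\ge1$ and $L\le x^2e^{2s}$, then $\mathbb P(\xi_j\le x+\sqrt j/s\ \ \forall j\le L)\le Cx/\sqrt{L+1}$.

(b) For a walk of length at most $n$, it is negligible that some $j$ with $|j-\tau(u)|\ge\rho$ has $\xi_{\tau(u)}-\xi_j<\eta|j-\tau(u)|^{1/2}$.

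(c) For $0\le y\le T$, $\ \mathbb P(|S_{\tau(u)}-S_{\tau(v)}|\le\sqrt n\,e^{-y/5})\le Ce^{-cy|u-v|}$.

*Proof.* (a) We use a correlation argument as in [DSW]. Let $\zeta$ be the first crossing time and $F(L)=\sqrt{L+1}\,\mathbb P(\zeta>L)$. For $L\ge1$, Harris's inequality and optional stopping give
$$cF(L)\le\mathbb E[\xi_L^-;\zeta>L]\le x+s^{-1}\mathbb E\sqrt{\zeta\wedge L}+\mathbb E[(\xi_\zeta-\xi_{\zeta-1})^+;\zeta\le L].$$
Truncating the $j$-th step at $j^{1/4}$ bounds the last term by $C\sum_{j\le L}j^{-3/4}\mathbb P(\zeta\ge j)$. Hence
$$F(L)\le Cx+C\sum_{j\le L}\Big(j^{-5/4}+\frac{1_{j>x^2}}{sj}\Big)F(j-1).$$
The coefficients have bounded sum, so Gronwall's inequality proves (a).

(b) Fix a dyadic range $\lambda\le|j-\tau(u)|<2\lambda$ with $\lambda\ge\rho\vee1$. There are $O(s)$ such ranges. By time reversal, assume $j<\tau(u)$.

Reverse the order of the ladder excursions before $\tau(u)$, which preserves the law. The event then produces a ladder epoch at least $\lambda$ of height at most $x=2\eta\sqrt\lambda$. Put $K=\lambda\vee\eta^{-1/2}$. Then either $\max_{j\le K}\xi_j\le x$, or $\xi_j\in(0,x]$ for some $\lambda\le j<K$. By (a) and the density bound, this has probability $O(\eta^{1/4})$.

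(c) We iterate the ladder decomposition, in the spirit of [GS]. Put $x=\sqrt ne^{-y/5}$ and
$$a_i=\mathbb P\big(\xi_i>\xi_j\text{ and }\langle v,S_i-S_j\rangle\ge-x\text{ for all }j<i\big).$$
Define $b_i$ likewise for $-S$. Both sequences are nonincreasing, by time reversal. With $q=1-1/n$, our probability is at most
$$\sum_i a_ib_{n-i}\le \frac Cn\Big(\sum_i q^ia_i\Big)\Big(\sum_i q^ib_i\Big).$$

Let $\zeta_l$ be the ladder epochs of $\xi$, and let $R_l=\langle v,S_{\zeta_l}\rangle$. Spitzer's identity [Sp], applied to the steps of $R$ tilted by $q^{\zeta_1}$, gives
$$\sum_i q^ia_i\le e\sum_{l\ge0}\mathbb E\big[q^{\zeta_l}e^{-(\max_{j\le l}R_j-R_l)/x}\big]=e\exp\sum_{l\ge1}\frac1l\mathbb E\big[q^{\zeta_l}e^{-R_l^-/x}\big].$$
The cyclic lemma [F, XII.6] gives $\sum_l l^{-1}\mathbb P(\zeta_l=\ell,S_\ell\in\cdot)=\ell^{-1}\mathbb P(\xi_\ell>0,S_\ell\in\cdot)$. Multiplying the bounds for $a_i$ and $b_i$, our probability is at most
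$$C\exp\Big(-c\sum_{\ell\le n}\ell^{-1}\,\mathbb P(\xi_\ell>0,\ \langle v,S_\ell\rangle<-x)\Big).$$
For $\ell\ge ne^{-y/5}$, the inner probability is at least $|u-v|/2\pi-Ce^{-y/10}$. This proves (c). ∎

## 3. Regularity of the path

Put $b=\lceil\rho\rceil$ and $\lambda_y=\eta^{100}ne^{-y}$. A *block* is an interval $[jb,(j+1)b)$.

A cap is *quiet at $y$* if no pair of times exposed by its directions has depth within $50h$ of $y$. It is *simple at $y$* if any two such pairs $i<j$ and $i'<j'$ satisfy $|i-i'|,|j-j'|<\lambda_y$.

Suppose a cap is simple at $y$ and has an exposed pair $i<j$ of depth within $49h$ of $y$. Then every exposed time within $\eta^{-49}ne^{-y}$ of $\{i,j\}$ is within $\lambda_y$ of $i$ or $j$. To see this, pair it with the farther of $i$ and $j$.

**Lemma 3.** Fix $E$. Outside a negligible event, the following hold.

* **(R1)** $|S_j-S_i|\le h\sqrt{|j-i|\vee\rho}$ for every vertex time $i$ and every $j$.
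* **(R2)** Each $E$-facet $(G,u)$ of depth at most $3s/2$ satisfies $\max_a|\langle z,\Delta_a\rangle|/\sqrt{g_a}\ge\eta|z|$ for all $z\in E\cap u^\perp$. In particular, the projection of $\Delta_a$ on $E$ has length at least $\eta\sqrt{g_a}$.
* **(R3)** Each such facet satisfies $\langle u,S_j-S_{i_0}\rangle\le-\eta\sqrt{\operatorname{dist}(j,G)}$ whenever $\operatorname{dist}(j,G)\ge\rho$.
* **(R4)** The times exposed by any one cap meet at most $h^C$ blocks.
* **(R5)** If $s\le T$, no vertex time exceeds $(1-\eta)n$.

Moreover, for a fixed cap and $0\le y\le s+2$,
$$\mathbb P(\text{not quiet at }y)\le h^C/s,\qquad \mathbb P(\text{not simple at }y)\le h^C/s^2. \tag{3}$$

*Proof.* **(R1).** For $\lambda\in\{b,2b,4b,\dots\}$ put
$$J_\lambda(i)=\big(\lambda\lfloor i/\lambda\rfloor+[-\lambda,2\lambda]\big)\cap[0,n].$$
These intervals are nested. It suffices to show that the path over $J_\lambda(i)$ has diameter at most $h\sqrt\lambda/2$, for all $\lambda$ and all vertex times $i$. Failure for some $\lambda>n$ is negligible.

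Otherwise let $\lambda$ be the largest failing scale for a time $i$ exposed by $v$. Then the diameter over $J=J_\lambda(i)$ is at most $h\sqrt\lambda$, and $|S_j-S_i|\le h\sqrt{|j-i|}$ for $j\notin J$. Replace $v$ by the nearest point of a $1/(sh)$-net. In this direction, the two walks leaving $J$ satisfy the constraint of Lemma 2(a) with $x=2h\sqrt\lambda$.

If these walks have lengths $L_1,L_2$, this has probability at most $Ch^2\lambda/\sqrt{(L_1+\lambda)(L_2+\lambda)}$. The sum over positions of $J$ is $O(h^2)$. The two walks are independent of the increments in $J$, where failure is negligible. There are only $s^C$ net points and scales, so (R1) follows.

**(R2).** Use (P). Failure forces some projected $\Delta_a/\sqrt{g_a}$ to lie within $C\eta$ of the span of the others. This has probability $O(\eta)$. The mean number of facets considered is $O(s^k)$.

**(R3).** Use (P) again. The base walk is independent of $u$, so Lemma 2(b) applies to it.

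Consider a loop made from a walk $Y$ of length $g$. The shorter cyclic interval between its maximum and a violating time lies in one of at most eight fixed cyclic arcs of $\lfloor3g/4\rfloor$ steps. Given the increments on such an arc and the other loops, $Y_g$ has density at most $Cg^{-d/2}$, and $Y_g$ determines $\pm u$. Integrating over $|Y_g|\le h\sqrt g$ bounds the probability of violation by $Ch^d$ times the bound of Lemma 2(b). The event $|Y_g|>h\sqrt g$ is negligible.

**(R4), (R5) and (3).** Fix a cap with centre $u$. Call $a\in b\mathbb Z$ *active* if its block contains a time exposed by the cap. Assume (R1).

If $a$ is active, both walks leaving $a$ satisfy the constraint of Lemma 2(a) with $x=2h\sqrt b$, in one of $h^C$ net directions.

If $i$ and $j$ are both exposed by the cap, then $|\langle u,S_j-S_i\rangle|\le10r|S_j-S_i|$. So active points $a$ and $a+g$ satisfy
$$|\langle u,S_{a+g}-S_a\rangle|\le Ch(r\sqrt g+\sqrt\rho).$$

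Take $a_1<\dots<a_p$ with $g_l=a_{l+1}-a_l$. Apply Lemma 2(a) to the two outer intervals, and to the first and last $\lfloor g_l/3\rfloor$ steps of each gap. Apply the density bound to the remaining steps of each gap. This gives
$$\mathbb P(\text{all active, (R1)})\le \frac{h^{Cp}\,b}{\sqrt{(a_1+b)(n-a_p+b)}}\prod_{l<p}\frac b{g_l}\Big(\frac1s+\sqrt{\frac\rho{g_l}}\Big). \tag{4}$$
For fixed gaps, the prefactor sums over $a_1$ to $O(h^{Cp})$. Each factor of the product sums over $g_l\in b\mathbb N\cap[1,n]$ to $O(1)$. It sums to $O(h/s)$ if $|\sigma(g_l)-y|\le200h$.

So on (R1), the $p$-th moment of the number of active points is at most $C_ph^{Cp}$. Markov's inequality and a union bound over $O(r^{1-d})$ caps give (R4). The case $p=1$ of (4) gives (R5). The case $p=2$ gives the first bound in (3).

If the cap is not simple, some endpoint of the second pair is at distance at least $\lambda_y$ from both $i$ and $j$. Either this endpoint, together with $i$ and $j$, forms a triple whose two gaps have depth within $101h$ of $y$, or the two pairs span disjoint intervals. The cases $p=3,4$ of (4) then give the second bound. ∎

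## 4. Stability of facets

**Lemma 4.** Suppose $S$ satisfies (R1) and an $E$-facet $(G,u)$ satisfies (R2) and (R3). Let $\rho\le\lambda\le\eta^{10}\min_ag_a$, with no upper bound if $k=0$. Let $S'$ be another path, each of whose times $j'$ is related to at least one time $j$ of $S$, written $j\leftrightarrow j'$. Suppose $i_a\leftrightarrow i'_a$ and
$$|(S'_{j'}-S'_{i'_a})-(S_j-S_{i_a})|\le\eta^4\sqrt{|j-i_a|\vee\lambda}\quad\text{for all }a\text{ and all }j\leftrightarrow j'. \tag{5}$$
Say that $j'$ lies in *cluster $a$* if $j\leftrightarrow j'$ for some $j$ with $|j-i_a|<\lambda$. Then:

(i) Directions within $3\eta^2$ of $u$ expose only cluster times of $S'$.

(ii) Exactly one unit $u'\in E$ with $\langle u,u'\rangle>0$ gives all clusters the same maximal height, and $|u'-u|\le C\eta^3$. In general position, $u'$ is therefore the normal of an $E$-facet of $S'$ with one vertex in each cluster. Its edge vectors satisfy $|\Delta'_a-\Delta_a|\le2\eta^4\sqrt{g_a}$.

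*Proof.* Let $|v-u|\le3\eta^2$ and $L=|j-i_a|=\operatorname{dist}(j,G)\ge\lambda$. Then
$$\langle v,S'_{j'}-S'_{i'_a}\rangle\le(-\eta+3h\eta^2+\eta^4)\sqrt L<0,$$
which proves (i).

Cluster $a$ lies within $2h\sqrt\lambda$ of $S'_{i_a'}$. So any difference between points of clusters $a$ and $a-1$ is within $2\eta^4\sqrt{g_a}$ of $\Delta_a$. For $z\in E\cap u^\perp$, the maximal heights of these clusters in direction $u+z$ therefore differ by
$$\langle z,\Delta_a\rangle+\sqrt{g_a}\,R_a(z),\qquad\text{where } |R_a(0)|,\ \operatorname{Lip}R_a\le2\eta^4.$$
By (R2) and the contraction principle, these $k$ functions have a unique common zero, and it has norm $O(\eta^3)$. ∎

Taking $S'=S$ gives a uniqueness statement.

**(U)** Under (R1)–(R3), two $E$-facets of depth at most $3s/2$ coincide if their normals are within $\eta^2$. They also coincide if their normals lie in one cap and their corresponding times differ by less than some $\lambda$ as in Lemma 4.

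Combining (U) with (R4) gives a counting bound.

**(N)** Outside a negligible event, each cap contains at most $h^C$ normals of $E$-facets of depth at most $3s/2$. The total number of these facets has $L^p$ norm at most $C_ps^{k+C\varepsilon}$.

The second assertion follows by covering the unit sphere of $E$ with $O(r^{-k})$ caps and applying the first with every parameter $s'\ge s$. Consequently, negligible events contribute negligibly to expectations of products of facet counts. We use this without further comment. From now on $s\le T$.

**Lemma 5.** Fix subspaces $E$ and $F$. Outside a negligible event, the following holds. If an $E$-facet $(G,u)$ and an $F$-facet $(G',v)$ have depth at most $s$ and $\operatorname{dist}(G,G')\le ne^{-s/2}$, then $|u-v|\le r$.

*Proof.* Fix $i_a\in G$. By (R2), there is $z\in E\cap u^\perp$ with $|z|\le\eta^2$ and $\langle z,\Delta_l\rangle=\pm\eta^3\sqrt{g_l}$, the sign being positive exactly for $l\le a$. By (R1) and Lemma 4(i), every direction within $\eta^4$ of $(u+z)/|u+z|$ exposes only times within $\rho$ of $i_a$. The same holds for $G'$.

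A counterexample therefore gives points $u',v'$ of a fixed $\eta^4$-net with $|u'-v'|\ge r/2$ and $|S_{\tau(u')}-S_{\tau(v')}|\le\sqrt ne^{-s/5}$. By Lemma 2(c), this has probability at most $e^{Ch-ch^2}$. ∎

## 5. The STIT limit

Let $U=U_1\cup U_2$ be a set of at most $p$ directions, where $p$ is fixed and each $U_a$ lies within $2r$ of the centre of a cap. Assume that $U_2$ is empty or that the two caps are at distance at least $s^{-1/4}$.

Join $v,v'$ in the same $U_a$ when $|\tau(v)-\tau(v')|<ne^{-y}$. Let $\Pi_y$ be the partition of $U$ into connected components. Let $\Pi^*$ be the Markov chain, started from $\{U_1,U_2\}$, in which each class is independently cut at rate one by a uniform hyperplane through the origin. Its transition rates $q(\pi,\pi')$ are $O(r)$.

**Proposition 6.** The total variation distance between $\Pi_s$ and $\Pi_s^*$ is at most $h^Cs^{-1/2}$.

*Proof.* An *arc facet* is a facet for the plane spanned by two points of the same $U_a$, with normal on the arc between them. By Lemma 1, the mean number with gap $\ell$ is $O(r/\ell)$. We use two observations, valid outside negligible events.

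**(A)** Suppose $|\tau(v)-\tau(v')|\le L$, where $L\ge ne^{-s-2}$. Then all facets on the arc $[v,v']$ have gap at most $\eta^{-3}L$.

Indeed, their projected edges, oriented along the boundary, are nearly parallel. Their sum has length at most $h\sqrt L$ by (R1). Now apply (R2).

**(B)** Insert a loop as in Lemma 1, creating an arc facet with gap $\ell$, normal $u$ and depth in $[\sqrt s-1,s+1]$. Then $u$ is independent of $S$. By (R5) and Lemma 4(i), with $k=0$ and $\lambda=\eta^{-10}\ell$, each $\tau(v)$ with $v\in U$ moves by at most $2\eta^{-10}\ell$.

For $v$ in the other cap, Lemma 2(c) with $y=\sqrt s$ and (R1) give $|\tau(v)-\tau(u)|\ge\eta^{-10}\ell$. Lemma 4(i) then applies with $\lambda=\rho$. So a distance $L$ between two such times changes by at most $2\rho+\eta L$.

*A good event.* Fix $y_0=\sqrt s<y_1\le s$. With probability at least $1-h^C/s$, the path is regular in the sense of Lemma 3 and the following hold.

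1. Both caps are simple at every integer in $[0,s+2]$, and quiet at $y_0$ and $y_1$.
2. Every arc facet of depth at most $s+1$ has $|\langle v,\Delta_1\rangle|\ge\eta\sqrt{g_1}$ for all $v\in U$.
3. If an arc facet has depth $y\in[y_0-1,s+1]$, then no pair $\tau(v),\tau(v')$ with $v,v'$ in the other $U_a$ has depth within $40h$ of $y$.

Item 1 follows from (3), and item 2 from (P). By Lemma 1, (B) and (3), the mean number of arc facets violating item 3 is at most $Crs\cdot h^C/s$.

*Jumps correspond to facets.* Let $\pi'$ arise from $\pi$ by splitting a class into $A_1\ni v_1$ and $A_2\ni v_2$. Call a facet on $[v_1,v_2]$ a *witness* if its depth $y$ lies in $(y_0,y_1]$, the hyperplane $\Delta_1^\perp$ separates $A_1$ from $A_2$, and $\Pi_{y-30h}=\pi$.

We claim that on the good event every jump of $\Pi$ in $(y_0,y_1]$ splits one class in two, and that the number of witnesses is the indicator of the jump $\pi\to\pi'$ in this interval.

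Take an exposed pair $i<j$ of depth $y\in(y_0,y_1]$ in one cap. Let $K_1$ and $K_2$ be the times exposed by this cap within $\lambda_{\lceil y\rceil}$ of $i$ and of $j$. By simplicity, its other exposed times are at distance at least $\eta^{-48}(j-i)$. Let $B_a$ be the set of $v\in U$ in this cap with $\tau(v)\in K_a$. Between depths $y-40h$ and $y+40h$, the partition in this cap changes if and only if both $B_a$ are nonempty. The only change is then that $B_1\cup B_2$ splits into $B_1$ and $B_2$, at depth $y+O(\eta)$.

Suppose this split occurs. By (A), the maximizer stays in $K_1\cup K_2$ along any arc from $B_1$ to $B_2$. So the arc carries a facet joining $K_1$ to $K_2$, and it is unique by (U). By item 2 and (R1), its hyperplane separates $B_1$ from $B_2$. By item 3, the partition in the other cap does not change near depth $y$. So this facet is a witness for the jump.

Conversely, suppose $\{i,j\}$ is a witness. By (A), the gaps along $[v_1,v_2]$ are at most $p\eta^{-33}(j-i)$. Hence $\tau(v_1)\in K_1\cup K_2$ and $A_1\cup A_2=B_1\cup B_2$. Item 2 gives $\{A_1,A_2\}=\{B_1,B_2\}$. This proves the claim.

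*The forward equation.* By (B), insertion changes $\Pi_{\sigma(\ell)-30h}$ only if a cap is not quiet at that depth for $S$. So by (N), Lemma 1 and (3), the probability of the jump is
$$q(\pi,\pi')\sum_{y_0<\sigma(\ell)\le y_1}\frac{1+O(\ell^{-1/2})}{\ell}\,\mathbb P(\Pi_{\sigma(\ell)-30h}=\pi)+O(h^C/s).$$
Partitions only refine, so $y\mapsto\mathbb P(\Pi_y=\pi)$ has total variation at most $2$. The expression therefore equals
$$q(\pi,\pi')\int_{y_0}^{y_1}\mathbb P(\Pi_y=\pi)\,dy+O(h^C/s).$$
Thus the law of $\Pi_y$ solves the integrated forward equation of $\Pi^*$ with uniform error $h^C/s$. Markov semigroups contract $\ell^1$, so variation of constants multiplies this error by at most $1+Crs$. Finally, by (3) and the bound on the rates, both $\Pi_{y_0}$ and $\Pi^*_{y_0}$ equal $\{U_1,U_2\}$ with probability at least $1-h^Cs^{-1/2}$. ∎

*Proof of Theorem 2.* Take $s=t$ and $U_2=\emptyset$, and let $U_1$ consist of the directions of $u+x_i/t$. Then $\Pi_t$ is the partition in the theorem.

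A hyperplane with normal $au+\sqrt{1-a^2}\,\omega$, where $\omega\perp u$, cuts these points according to the signs of $ta+\sqrt{1-a^2}\langle\omega,x_i\rangle$. For a uniform normal, $\omega$ is uniform and independent of $a$, and $a$ has a continuous positive density at $0$. So the rates $tq$ converge to those given by a motion-invariant hyperplane measure. Two directions at angle $\theta$ are separated with probability $\theta/\pi$, so this measure is $\Theta$. ∎

## 6. Decomposition by depth

Fix $m$. Let $\phi(x_1,\dots,x_{d-1})$ be the sum of the internal angles at the $m$-faces of the simplex with vertices $0,x_1,x_1+x_2,\dots$.

Let $\beta$ denote internal angles. McMullen's relations [M] state that, for a proper face $F$, the sum $\sum_{G\supseteq F}\beta(F,G)\gamma(G)$ over faces $G$ of either fixed parity of dimension equals $\frac12$. Sum this over the $m$-faces $F$, using the parity of $d-1$. Since $P_n$ is simplicial,
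$$f_m=\sum_{\text{facets}}\phi(\Delta_1,\dots,\Delta_{d-1})+O\Big(\sum_{k\le d-3}\Gamma_k\Big). \tag{6}$$
By (2) and (N), the error is $o(t^{d-2})$ in $L^2$.

The sum of $\phi$ over all orderings of its arguments is $\kappa_m$. Indeed, the resulting simplices and their lattice translates form the Freudenthal triangulation, and the angles around each face sum to one. Translation classes of $m$-faces correspond to chains $\emptyset\subsetneq A_1\subsetneq\dots\subsetneq A_m\subseteq\{1,\dots,d-1\}$, and there are $\kappa_m$ such chains.

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$\theta_s(g)=\psi(s-\sigma(g)),\qquad \nu_s=\sum_{\ell\le n}\frac{1-\theta_s(\ell)}\ell\,\mathbb P(S_\ell\in\cdot).$$
The direction marginal of $\nu_s$ has density $T-s+O(1)$. A dot denotes $\partial/\partial s$.

Let $w$ be a list of $d-1-k$ linearly independent vectors. Let $\phi_w(\Delta_1,\dots,\Delta_k)$ be the sum of $\phi$ over all orderings of the $d-1$ vectors $w,\Delta$ that keep the $\Delta_a$ in order. Define
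$$N_w(s)=\sum_{w^\perp\text{-facets}}\phi_w(\Delta)\prod_{a=1}^k\theta_s(g_a),\qquad D_w(s)=\dot N_w(s)+\int N_{(w,y)}(s)\,\dot\nu_s(dy),$$
the latter for $k\ge1$. Consider
$$\sum_{k=0}^{d-1}\frac1{(d-1-k)!}\int N_w(s)\,\nu_s^{\otimes(d-1-k)}(dw).$$
At $s=0$ this is deterministic, and at $s=T$ it is the facet sum in (6). Differentiating in $s$ gives the exact identity
$$\sum_{\text{facets}}\phi=\text{const}+\sum_{k=1}^{d-1}I_k,\qquad I_k=\frac1{(d-1-k)!}\int_0^T\!\!\int D_w(s)\,\nu_s^{\otimes(d-1-k)}(dw)\,ds. \tag{7}$$

Integrating over planes $E$, set
$$W(s)=\frac12\int\sum_{E\text{-facets}}\theta_s(g_1)\,dE-\sum_{\ell\le n}\frac{\theta_s(\ell)}\ell.$$
Then $W(0)=0$, $W(T)=W_n$, and $\mathbb EW(s)=0$ by (P). For $k=1$ we have $\phi_w\equiv\kappa_m$. So $D_w$ depends only on the directions in $w$, and its average over uniform directions is $2\kappa_m\dot W$. For $s\le s_0$, the variables $D_w(s)$ and $W(s)$ are bounded in every $L^p$, by (N).

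### The insertion measure

Fix $w$ and $s\ge s_0$, and let $E=w^\perp$. Define a finite measure $Q$ by the following choices:

* choose $\ell$ with weight $\dot\theta_s(\ell)/\ell$;
* choose independent walks $Y$ and $S$ of lengths $\ell$ and $n$;
* choose an $(E\cap Y_\ell^\perp)$-facet $(G,u)$ of $S[0,n-\ell]$ with weight $\prod\theta_s(g_a)$;
* choose one of its $k$ times, each with weight one, and insert the loop there to get $\tilde S$.

By (P), $Q$ has mass $O(s^{k-1})$. By Lemma 1 and (N), the $Q$-law of $\tilde S$, and that of $S$ given $Y$, have densities of $L^2$ norm at most $s^C$ relative to $\mathbb P$. So negligible events remain negligible under $Q$.

By (R5), $S$ and $S[0,n-\ell]$ have the same hull outside a negligible event. Lemma 1 therefore gives, whenever $\|\Phi\|_4\le s^C$,
$$\mathbb E[D_w(s)\Phi]=\int\phi_w\cdot\big(\Phi(\tilde S)-\Phi(S)\big)\,dQ+\text{negligible}. \tag{8}$$
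Here $\phi_w$ is evaluated at the new facet.

Let $\chi$ be a $[0,1]$-valued, $1/r$-Lipschitz function, equal to $1$ within $2r$ of $u$ and to $0$ beyond $3r$. Split any sum over facets into *near* and *far* parts, by weighting a facet with normal $v$ by $\chi(v)$ and by $1-\chi(v)$.

From a fixed family of caps with bounded overlap, choose a cap $B=B(u)$ containing all directions within $5r$ of $u$. Only $O(r^{-k})$ caps of the family meet $E$. So Lemma 1, (N) and (3) give
$$Q(B\text{ is not simple at }s\text{ for }\tilde S)\le h^Cs^{k-2}. \tag{9}$$

**Lemma 7.** Let $s'\le s$. Let $w'$ be a list whose normalized vectors have least singular value at least $\eta$. Outside a set of negligible $Q$-mass, the far parts of $N_{w'}(s')$ and $\dot N_{w'}(s')$ differ negligibly between $S$ and $\tilde S$. If $s'\le s-30h$, the same holds for the near parts.

*Proof.* Relate the times of $S[0,n-\ell]$ and $\tilde S$ in the natural way, relating all loop times to the insertion time. The left side of (5) is at most the diameter of the loop, which is at most $2h\sqrt\ell$ by (R1). It vanishes unless the interval between $j$ and $i_a$ reaches the insertion.

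By Lemma 5, a far facet of either path has all its times at distance more than $ne^{-s/2}$ from the insertion. So Lemma 4 applies to it with $\lambda=\rho$. To a facet of depth at most $s-30h$, Lemma 4 applies with $\lambda=\eta^{-10}\ell$.

In each case we obtain a facet of the other path. The normal moves by $O(\eta^3)$, and the depths of the gaps change by $O(\eta)$. This matching is injective by (U).

By (R1) and (R2), the vectors $\Delta_a/\sqrt{g_a}$ and the normalized vectors of $w'$ together have least singular value at least $c\eta^2/h$. So the simplices defining $\phi_{w'}$ change by a linear map within $Ch\eta^2$ of the identity. Their angles, being Gaussian measures of cones, change by $O(\eta)$.

All weights are nonnegative. Thus each path's sum is at most the other's plus $s^C\eta$. ∎

**Lemma 8.** Fix $k\ge1$. Let $D(s)=\int D_w(s)\,\alpha_s(dw)$, where the $\alpha_s$ are deterministic signed measures and the directions of $w$ have joint density at most $1$ under $|\alpha_s|$. For $s'\le s$ and $s\ge s_0$,
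$$|\mathbb ED(s)D(s')|\le h^Cs^{2k-d}\,1_{\{s'>s-30h\}}+\text{negligible}. \tag{10}$$
If instead the density is at most a nondecreasing function $a(s)$, then
$$\Big\|\int_x^TD(s)\,ds\Big\|_2^2\le C\int_x^Ta(s)^2(1+s)^{2k-d+C\varepsilon}\,ds. \tag{11}$$

*Proof.* Apply (8) with $\Phi=D(s')$. The lists excluded in Lemma 7 have negligible measure. So only near parts matter, and only when $s'>s-30h$.

By (N), the near part of $D_{w'}(s')$ is at most $h^C$ in absolute value. It vanishes unless every vector of $w'$ is within angle $O(r)$ of $u^\perp$. Such lists have measure $O(r^{d-1-k})$. Multiplying by the mass $O(s^{k-1})$ of $Q$ gives (10), and integration gives (11). ∎

## 7. Dimensions two and three

Take $k=1$, and average $Q/2$ over uniform planes $E$. Call the result $Q$ again. Under it, $\ell$ has weight $\dot\theta_s(\ell)/\ell$, the vector $u$ is uniform on the unit sphere of $Y_\ell^\perp$, and $S$ is independent of $(\ell,Y,u)$.

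Let $\delta$ be the change in $W(s)$ from $S$ to $\tilde S$. Put $\Lambda=\frac12$ if $d=2$. If $d=3$, put
$$\Lambda=\frac1{2\pi}\operatorname{length}\big\{v\in Y_\ell^\perp:\ |v|=1,\ |v-u|\le2r,\ |\tau(v)-\tau(u)|<ne^{-s}\big\},$$
where $\tau$ refers to $S$.

**Lemma 9.** We have $\int\delta^2\,dQ\le h^Cs^{4-2d}$ and $\int|\delta-\theta_s(\ell)\Lambda|\,dQ\le h^Cs^{1-d}$.

*Proof.* By Lemma 7, we need only consider near $F$-facets with weight $\theta_s-\theta_{s-30h}$, where $F$ is a uniform plane. There are at most $h^C$ of them, and they exist only for a set of planes of measure $O(r^{d-2})$. This gives the first bound.

It also shows that for the second bound we may discard an event of mass $h^C/s$. By (3) and (9), we may therefore assume that $B$ is quiet at $s$ for $S$ and simple at $s$ for $\tilde S$.

Then $S$ has none of these facets. In $\tilde S$, their two times lie within $\lambda_s$ of the two ends of the loop. By (U), there is at most one for each $F$. By Lemma 5 its normal is within $r$ of $u$, so its weight is $\theta_s(\ell)+O(\eta)$. For $d=2$ it is the inserted facet, and we are done.

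Let $d=3$, and let $v$ be the unit vector of $F\cap Y_\ell^\perp$ nearer to $u$. Outside a negligible event, the projection of $Y_\ell$ on $F$ has length at least $\eta\sqrt\ell$. By (R1), the normal of our facet must then be within $\eta^{10}$ of $v$. In particular we need only consider $|v-u|\le2r$.

By Lemma 4(i) with $k=0$, directions within $\eta^2$ of $v$ expose in $\tilde S$ only times within $2\eta^{-10}\ell$ of $\tau(v)$. Quietness leaves two cases.

* If $|\tau(v)-\tau(u)|>\eta^{-50}ne^{-s}$, these times are far from the loop, so the facet does not exist.
* If $|\tau(v)-\tau(u)|<\eta^{50}ne^{-s}$, simplicity puts these times within $\lambda_s$ of the ends of the loop. Rotating $v$ in $F$ by $\pm\eta^2$ selects opposite ends, because $\eta^3\sqrt\ell\gg h\sqrt{\lambda_s}$. Some intermediate direction exposes times near both ends, so the facet exists.

For uniform $F$, the vector $v$ is uniform on a half-circle. With the factor $\frac12$ in $W$, this gives $\theta_s(\ell)\Lambda$. ∎

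Let $\bar\Lambda(S)$ be the integral of $\theta_s(\ell)\Lambda$ over $(\ell,Y,u)$. By Riemann summation,
$$\sum_\ell\dot\theta_s(\ell)\theta_s(\ell)/\ell=\tfrac12+O(e^{s-t}).$$
So for $d=2$ we have $\bar\Lambda=\frac14+O(e^{s-t})$.

For $d=3$, $\bar\Lambda$ integrates the indicator of $\{|\tau(u)-\tau(v)|<ne^{-s}\}$ against a deterministic measure whose $u$-marginal has density $O(r)$. By Proposition 6, this indicator has mean $e^{-s\angle(u,v)/\pi}+O(h^Cs^{-1/2})$. Two such indicators with $|u-u'|\ge2s^{-1/4}$ have covariance $O(h^Cs^{-1/2})$. The remaining pairs have mass $O(r^2s^{-1/2})$. Since $\frac1{2\pi}\int_{\mathbb R}e^{-s|x|/\pi}dx=1/s$, we get
$$\|\bar\Lambda-1/(2s)\|_2\le h^Cs^{-5/4}+Ce^{s-t}/s.$$

### The central limit theorems

Put $\omega(s)=\frac12$ for $d=2$ and $\omega(s)=1/s$ for $d=3$. Let $F$ be a function with bounded second and third derivatives. Apply (8) to $\Phi=F'(W(s))$, and use Taylor's formula and Lemma 9. For $s\ge s_0$ this gives
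$$\frac d{ds}\mathbb EF(W(s))=\frac{\omega(s)}2\,\mathbb EF''(W(s))+e_F(s),$$
where
$$\int_{s_0}^T|e_F|\le C|F'(0)|+C\begin{cases}t^{C\varepsilon}\|F''\|_\infty+t^{1+C\varepsilon}\|F'''\|_\infty,&d=2,\\ \|F''\|_\infty+\|F'''\|_\infty,&d=3.\end{cases}$$
Taking $F(x)=x^2$ gives
$$\mathbb EW_n^2=t/2+O(t^{C\varepsilon})\quad(d=2),\qquad \mathbb EW(s)^2=\log(1+s)+O(1)\quad(d=3). \tag{12}$$
For $F(x)=e^{izx/\sqrt{V_n}}$, the total error tends to zero. Solving the linear equation gives $\mathbb Ee^{izW_n/\sqrt{V_n}}\to e^{-z^2/2}$.

For $d=2$ we have $f_0=f_1=2\Gamma_1$, so Theorem 1 is proved in the plane.

### Proof of (1) for $d=3$

By (11) and integration by parts,
$$I_1=2\kappa_m\int_0^TW(s)\,ds+O_{L^2}(t^{C\varepsilon}).$$
By (10), $\mathbb E[W(s)(W(T)-W(s))]=O(1)$. So (12) gives $\|W(T)-W(s)\|_2^2=\log\frac T{1+s}+O(1)$. Hence $I_1=2\kappa_mtW_n+O_{L^2}(t)$. By (6) and (7), it remains to show that $\|I_2\|_2=O(t)$.

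*Claim.* Under (R1)–(R3), a cap that is simple at $s$ contains at most two normals of facets of $P_n$ with depth in $[s-31h,s]$.

Suppose there are three. Their smallest gaps have the same endpoints up to $\lambda_s$. By (R1) and (R2), the normals lie within $\eta^{48}$ of one great circle. By (U) they are $\eta^2$-separated. So, after relabelling,
$$v_2=\alpha v_1+\alpha' v_3+O(\eta^{48}),\qquad \eta^2/2\le\alpha,\alpha'\le2.$$
Write an edge vector of the second facet, with gap $g$, as $\pm(S_j-S_i)$, where $i$ is an end of its smallest gap. By (R1), $\langle v_l,S_j-S_i\rangle\le h\sqrt{\lambda_s}$ for $l=1,3$, while this inner product is zero for $l=2$. Hence $|\langle v_1,S_j-S_i\rangle|\le\eta^{40}\sqrt g$ for both edge vectors. Now (R2) gives $|v_1-v_2|\le2\eta^{39}$, a contradiction. This proves the claim.

For $k=2$ the list $w$ is empty and $\phi$ is a positive constant, so we drop the subscript. By (10),
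$$\mathbb EI_2^2=2\int_{s_0}^T\mathbb E[D(s)\Phi_s]\,ds+O(1),\qquad \Phi_s=\int_{s-30h}^sD(s')\,ds'.$$
Apply (8) with the measure $Q$ for $k=2$, which has mass $O(s)$. By Lemma 7, only near parts matter.

The functional $\Phi_s$ equals $N(s)-N(s-30h)$ plus the terms involving $\dot\nu$. By (N), the near part of the latter is $O(h^Cr)$. The near part of $N(s)-N(s-30h)$ is nonnegative for $S$. For $\tilde S$, it is $O(1)$ by the claim when $B$ is simple, and at most $h^C$ otherwise. The second case has mass at most $h^C$, by (9).

So $\mathbb E[D(s)\Phi_s]\le Cs$, and $\mathbb EI_2^2\le Ct^2$. This proves Theorem 1 for $d=3$.

## 8. Dimensions four and higher

**Proof of (1).** For $k\ge2$, (11) gives
$$\|I_k\|_2^2\le Ct^{C\varepsilon}(t^{2d-6}+t^{d-1})=o(t^{2d-4}).$$
In $I_1$, the directions of $w$ have density $t^{d-2}\big(1+O((1+s)/t)\big)$. Applying (11) to the error term gives
$$I_1=\frac{2\kappa_m}{(d-2)!}\,t^{d-2}\big(W_n+O_{L^2}(t^{-1/2+C\varepsilon})\big).$$
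Together with (6) and (7), this proves (1) after centring.

**Convergence and universality.** By (11), $\|W_n-W(s)\|_2^2\le Cs^{-1+C\varepsilon}$ uniformly in $n$. So it suffices to treat $W(s)$ for fixed $s$.

By the theorems of Donsker and Skorokhod, couple the walks so that their rescaled paths converge uniformly almost surely. Given lengths $n$ and $n'$, multiply the second walk by $\sqrt{n/n'}$. Relate $j\leftrightarrow j'$ when $|j/n-j'/n'|\le1/\min(n,n')$.

Use Lemmas 3 and 4 with a fixed large parameter $s'\ge s$ and with $\lambda=\rho$. Condition (5) holds with probability tending to one as $n,n'\to\infty$. Match facets in both directions as in Lemma 7, and then let $s'\to\infty$. This shows that $\sum_{E\text{-facets}}\theta_s(g_1)$ is Cauchy in probability for each plane $E$.

By (N) and dominated convergence, $W(s)$ is Cauchy in $L^2$ under this coupling. Hence so is $W_n$. Interleaving walks with two different step laws shows that the law of the limit $Z_d$ depends only on $d$.

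**The lower tail.** We may take Gaussian steps. Fix a large $x$, put $L=\lfloor ne^{-x}\rfloor$, and let $n\to\infty$. Constants below do not depend on $x$.

Choose $d+1$ evenly spaced time intervals of length $L$, the first starting at $0$ and the last ending at $n$. Call the paths over them *pieces*. Translated to start at the origin, they are independent walks $Y^0,\dots,Y^d$. Let $K$ be the convex hull of the pieces.

Define another law $\mathbb P^*$ for the pieces. The $Y^a$ keep their law, and piece $0$ starts at the origin. Piece $a\ge1$ starts at an independent uniform point of the ball of radius $\sqrt L$ about $\sqrt n\,e_a$.

Let $\chi_0(Y)\in[0,1]$ be a Lipschitz function of $(\operatorname{conv}Y,Y_L)/\sqrt L$, with the Hausdorff metric on convex sets. We require it to vanish unless $\operatorname{conv}Y$ has diameter at most $10\sqrt L$ and contains the balls of radius $\sqrt L$ about both endpoints of $Y$. Wiener measure has full support, so we can choose $\chi_0$ such that $\chi=\prod_a\chi_0(Y^a)$ satisfies $\mathbb E^*\chi\ge c$.

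On $\{\chi>0\}$, the $\mathbb P$-density of the starting points given the $Y^a$ is at least $e^{-Cx}$ times their $\mathbb P^*$-density. Under $\mathbb P^*$, on this event, $K$ has diameter $O(\sqrt n)$. It contains a ball of radius $c\sqrt n$, and a ball of radius $\sqrt L$ about each endpoint of each piece.

Each Gaussian bridge joining consecutive pieces then stays in $K$ with probability at least $e^{-Cx}$. Indeed, by convexity each endpoint is joined to the large ball by a chain of $O(x)$ balls in $K$ with geometrically growing radii. By scaling, following each link on its natural time scale costs a constant factor, as does joining the two chains. The bridge normalization costs at most a further factor $e^{-Cx}$. When all the bridges stay in $K$, we have $P_n=K$. Hence
$$\mathbb E(W_n+x/2)^-\ge e^{-Cx}\,\mathbb E^*\big[\chi\cdot(H_n-x/2-\Gamma_1(K))\big]. \tag{13}$$

We now bound $\Gamma_1(K)$. The sum $\sum_e\gamma(e)|e|$ over the edges of $K$ is its first intrinsic volume, which is $O(\sqrt n)$. Edges between different pieces have length at least $c\sqrt n$, so they contribute $O(1)$ to $\Gamma_1(K)$.

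For edges with gap $\ell$ inside piece $a$, apply (2) and Lemma 1 to that piece. Insertion changes $\chi$ by $O(\sqrt{\ell/L})$ in mean. The new facet is a facet of $K$ only if the original piece $a$ is the highest piece in direction $u$. These events are disjoint for different $a$. So the edges with gap $\ell$ contribute at most $\ell^{-1}(\mathbb E^*\chi+C\sqrt{\ell/L})$ to $\mathbb E^*[\chi\,\Gamma_1(K)]$. Summing over $\ell$,
$$\mathbb E^*[\chi\,\Gamma_1(K)]\le H_L\,\mathbb E^*\chi+C.$$

Since $H_n-H_L\to x$, inequality (13) gives $\mathbb E(Z_d+x/2)^-\ge e^{-Cx}$ for all large $x$. If $\mathbb Ee^{-\lambda Z_d}$ were finite, the left side would be $O(e^{-\lambda x/2})$. So $\mathbb Ee^{-\lambda Z_d}=\infty$ for $\lambda>2C$. This completes the proof of Theorem 1. ∎
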